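\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Joint spectrum and generic finiteness property for matrix products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, in every dimension and for any number of matrices, Lebesgue almost every finite set of totally positive matrices has the finiteness property: its joint spectral radius is attained by a finite product, and this persists under perturbation. This proves Maesumi's conjecture for totally positive matrices. We then describe the joint spectrum of almost every Schottky family in $\GL(d,\R)$. Almost every supporting hyperplane meets it at a vertex, and this vertex is the normalized Jordan projection of a finite product.
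\end{abstract}

\section{Generic finiteness property}
\subsection{Introduction}
Let $A=(A_1,\dots,A_k)$ be a tuple of real $d\times d$ matrices. For a word $w=w_1\dots w_n$ in the letters $1,\dots,k$, put $|w|=n$ and $A_w=A_{w_1}\cdots A_{w_n}$. The upper and lower joint spectral radii of $A$ are
$$\varrho^+(A)=\lim_{n\to\infty}\max_{|w|=n}\|A_w\|^{1/n},\qquad \varrho^-(A)=\lim_{n\to\infty}\min_{|w|=n}\|A_w\|^{1/n}.$$
By the Berger--Wang identity \cite{BW}, $\varrho^+(A)=\sup_w\rho(A_w)^{1/|w|}$, where $\rho$ is the spectral radius. The tuple has the \emph{finiteness property} if this supremum is attained. Lagarias and Wang \cite{LW} conjectured that this always happens, and Bousch and Mairesse \cite{BM} showed that it does not; see also \cite{HMST,MS,JP}.

The counterexamples appear to be rare. Maesumi \cite[Conjecture 8]{Ma} conjectured that Lebesgue almost every tuple has the finiteness property, and Bochi and Laskawiec \cite{BL} suggested that the exceptions are also nowhere dense. This is the matrix form of the Hunt--Ott conjecture \cite{HO} that typical optimal orbits are periodic (see \cite{Bo}). For Birkhoff averages, periodicity is known to be typical in the topological sense by Contreras \cite{Co}, and in the sense of prevalence by \cite{DLZ,HKL}. These results perturb the potential in an infinite dimensional space, whereas a tuple of matrices has only $kd^2$ parameters.

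The published results on Maesumi's conjecture that we know of concern dimension two. For pairs of $2\times2$ matrices, the optimal sequences have been classified in several regions, where they are short periodic words or Sturmian sequences \cite{BM,MS,JP,La}. For more than two matrices, the closest result is the following.

\begin{theorem}[Bochi--Rams \cite{BR}]
If $A\in\GL(2,\R)^k$ is dominated and satisfies the non-overlapping condition, then the measures that maximize or minimize the top Lyapunov exponent are carried by subshifts of zero entropy.
\end{theorem}

\subsection{Statement of main result}
\begin{definition}
A tuple $A$ is \emph{stably finite} for $\varrho^+$ if there are words $w^1,\dots,w^l$ such that $\varrho^+(A')=\max_i\rho(A'_{w^i})^{1/|w^i|}$ for all $A'$ close to $A$. For $\varrho^-$ we replace the maximum by a minimum.
\end{definition}

A matrix is \emph{totally positive} if all its minors are positive. It is $\mathrm{TP}_2$ if its entries and its $2\times2$ minors are positive. Both conditions are open.

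\begin{theorem}\label{thmA}
Let $d,k\geq2$. Among the $k$-tuples of $\mathrm{TP}_2$ matrices of size $d$, those that are stably finite for both $\varrho^+$ and $\varrho^-$ form an open set of full Lebesgue measure. In particular, almost every finite set of totally positive matrices has the finiteness property.
\end{theorem}

In dimension two the method does not need positive entries.

\begin{theorem}\label{thmB}
Let $k\geq 2$. Almost every $k$-tuple of real $2\times2$ matrices with positive determinants is stably finite for $\varrho^+$.
\end{theorem}

\begin{remark}
1. No separation or non-overlapping condition is assumed.\\[3pt]
2. The exceptional set is not empty, already for totally positive pairs of size two \cite{JP}. In Theorem \ref{thmB} one cannot require a unique optimal periodic orbit \cite{BL}.\\[3pt]
3. We do not settle Maesumi's conjecture for arbitrary matrices. The proof needs a uniform gap after the first and after the second singular value along optimal sequences, and a connectedness condition. See Theorem \ref{general}, which contains all our results.
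\end{remark}

\subsection{The idea of the proof}
An optimal measure lives on a subshift $K$, which we call a ground set. We show in three steps that $K$ is a periodic orbit.

First, if two points of $K$ share a word, exchanging their futures cannot increase the growth. This is an inequality for a cross-ratio, as in \cite{BM,BR}. For a long common word, the logarithm of the cross-ratio is nearly a function of the pasts times a function of the futures. A counting argument shows that, for almost every $A$, these factors do not vanish on $K$. They then order $K$ and turn the shift into an interval exchange.

Second, an interval exchange carries a finite dimensional space of signed, finitely additive invariant measures. Optimality gives an equation on $A$ for each of those of total mass zero. For almost every $A$, such an equation holds at $A$ only if it holds for all nearby tuples.

Third, we continue these identities analytically to the transfer matrices of a Schr\"odinger operator whose potential is read from $K$. There they say that the integrated density of states takes finitely many values in the gaps of the spectrum. By Kotani's theorem \cite{Ko}, this is impossible unless $K$ is periodic. This step borrows from gap labelling \cite{BBG} and from the use of the avalanche principle by Damanik and Lenz \cite{DL}. The forests in Lemma \ref{currents} are those of the theory of tree sets \cite{Tree}.

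\section{Joint spectrum}
\subsection{Introduction}
For $g\in\GL(d,\R)$, the Cartan projection $\kappa(g)\in\R^d$ and the Jordan projection $\lambda(g)\in\R^d$ list, in decreasing order, the logarithms of the singular values $\sigma_i(g)$ and of the moduli of the eigenvalues. Let $S=\{A_1,\dots,A_k\}$ generate a Zariski dense semigroup. Then $\frac1n\kappa(S^n)$ converges to a compact convex set $J(S)$. This is the \emph{joint spectrum}, introduced by Sert \cite{Se} and studied by Breuillard and Sert \cite{BS}. It is the effective support of the large deviation rate function for random walks with support $S$, and the extreme values of its first coordinate are $\log\varrho^\pm(A)$.

The note \cite{Se} asks for a description of this limit set. It is shown in \cite{BS} that every polytope with non-empty interior in the Weyl chamber occurs, and that the joint spectrum of a finite set need not be a polytope. We describe its typical shape.

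\subsection{Statement of the main results}
Let $\mathcal G$ be the set of $(g_a)\in\GL(d,\C)^k$ such that the leading principal minors of all the matrices $g_a^{-1}g_b$ are non-zero. For $Q$ relatively compact in $\mathcal G$ and $\epsilon>0$, let $\mathcal S(Q,\epsilon)$ be the set of tuples $(g_aD_ag_a^{-1})_a$, where $(g_a)\in Q$ and each $D_a$ is an invertible diagonal matrix whose entries satisfy $|D_{a,i+1}|<\epsilon|D_{a,i}|$. These are the Schottky families of Benoist \cite{Be}, with $Q$ in the role of the transversality constant.

\begin{definition}
A \emph{periodic vertex} of $J(S)$ is a point of the form $\lambda(A_w)/|w|$ at which the normal cone of $J(S)$ has non-empty interior.
\end{definition}

\begin{theorem}\label{thmC}
Let $d,k\geq2$, and let $\mathcal V\subset\GL(d,\R)^k$ be one of the following open sets.\\[3pt]
(a) The tuples of $\mathcal S(Q,\epsilon)$ with real $g_a$ and $D_a$, where $Q$ is open and relatively compact in $\mathcal G\cap\GL(d,\R)^k$ and $\epsilon$ is small in terms of $Q$.\\[3pt]
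(b) The totally positive tuples, if $d\leq4$.\\[3pt]
Then, for almost every $A\in\mathcal V$, the normal cones at the periodic vertices of $J(S)$ cover an open set of linear forms of full measure.
\end{theorem}

\begin{remark}
1. In other words, the curvature measure of $J(S)$ is purely atomic, and its atoms are normalized Jordan projections.\\[3pt]
2. For totally positive tuples with $d\geq5$, the proof gives a periodic vertex for almost every linear form whose maximum is attained at a point $x$ where the smallest of the numbers $x_i-x_{i+1}$ occurs only once. We do not know how to exclude ties when $d\geq 5$.
\end{remark}

\section{Dominated tuples and ground sets}
\subsection{Domination}
Let $T$ be the shift on $\Sigma=\{1,\dots,k\}^\Z$. We write a point $x$ as $ps$, with past $p=\dots x_{-2}x_{-1}$ and future $s=x_0x_1\dots$, or as $pvs$ when a word $v$ is singled out. For a subshift $X$, let $\cL(X)$ be its language, $\cL_n(X)$ the words of length $n$ in it, and $\ent(X)$ its entropy. If $X$ is a subshift of finite type (SFT), there is $n_X$ such that $pvs\in X$ whenever $|v|\geq n_X$, $pv$ is a past of $X$ and $vs$ is a future of $X$. For a word $w$, we denote by $\Sigma_wg$ the Birkhoff sum of $g$ over one period of $w^\infty$. A function of a half-sequence is H\"older if it varies by $O(\tau^n)$ when the $n$ letters nearest to the origin are fixed. The letters $C$ and $\tau<1$ denote positive constants.

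A tuple $B$ of invertible complex matrices has a \emph{gap at $i$} on $X$ if $\sigma_{i+1}(B_w)\leq C\tau^{|w|}\sigma_i(B_w)$ for all $w\in\cL(X)$. This is void if $i=0$ or if $i$ is at least the size of the matrices. A gap is equivalent to a dominated splitting \cite{BG}, and we use the following standard consequences \cite{BG,Ru}.

Having a gap is an open condition. If $B$ has a gap at $1$, the futures and pasts of $X$ carry vectors $u(s)$ and covectors $\xi(p)$, defined up to scalars, such that $B_au(s)$ is parallel to $u(as)$ and $\xi(p)B_a$ is parallel to $\xi(pa)$. Suppose that $B$ depends holomorphically on a parameter in a small polydisc with real centre, and is real for real parameters. Then $u$ and $\xi$ can be chosen with the same two properties, uniformly bounded and H\"older, and with $|\xi(p)u(s)|\geq1/C$ for $ps\in X$. Moreover,
\begin{equation}\label{dom}
B_v=t\,\big(u(vs)\,\xi(pv)+O(\tau^{|v|})\big)\qquad(pvs\in X),
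\end{equation}
where the scalar $t$ is holomorphic, real for real parameters, and $|t|\asymp\|B_v\|$.

For $x\in\R^d$ put $\omega_i(x)=x_1+\dots+x_i$ and $\alpha_i(x)=x_i-x_{i+1}$. Fix a linear form $\varphi=\sum_{i=1}^d\varphi_i\omega_i$ such that
$$I=I(\varphi)=\{i<d \;|\; \varphi_i\neq0\}$$
is not empty. Let $\mathcal D_I(X)\subset\GL(d,\C)^k$ be the open set of tuples with gaps on $X$ at $i-1$, $i$ and $i+1$, for all $i\in I$. For such a tuple and $i\in I$, both $B=\wedge^iA$ and $\wedge^2B$ have a gap at $1$. We denote their vectors and covectors by $u_i,\xi_i$ and $\bar u_i,\bar\xi_i$. As limits of wedges of the two top singular vectors of $B_w$, the bivectors $\bar u_i$ and $\bar\xi_i$ have the form $u_i\wedge u'$ and $\xi_i\wedge\xi'$.

The H\"older function
$$f_A(s)=\sum_{i\in I}\varphi_i\log\frac{\|\wedge^iA_{s_0}\,u_i(Ts)\|}{\|u_i(Ts)\|}+\varphi_d\log|\det A_{s_0}|$$
has Birkhoff sums $\varphi(\kappa(A_w))+O(1)$. It satisfies $\Sigma_wf_A=\varphi(\lambda(A_w))$ and $\int f_A\,d\mu=\varphi(\vec\lambda(\mu,A))$, where $\vec\lambda(\mu,A)$ is the Lyapunov vector of the invariant measure $\mu$. We call $\mu$ \emph{$\varphi$-maximizing} if it maximizes this integral among invariant probability measures on $X$. On a small polydisc with real centre, we may instead take logarithms of the ratios of $\wedge^iA_{s_0}u_i(Ts)$ to $u_i(s)$ and of the determinants, after removing their signs at the centre. This gives a uniformly H\"older function $\tilde f_A$ which is holomorphic in $A$, is real for real $A$, and has real part cohomologous to $f_A$.

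\subsection{The principal component}
If $\epsilon$ is small in terms of $Q$, the tuples in $\mathcal S(Q,\epsilon)$ have all gaps on $\Sigma$. As $\epsilon\to0$, the flags attached to a future $s$ and to a past $p$ converge uniformly to those given by the columns of $g_{s_0}$ and by the rows of $g_{p_{-1}}^{-1}$ (see \cite{Be}). The set $\mathcal G$ is connected, so is the set of admissible $D_a$, and one can always move first to a smaller $\epsilon$. Hence all these tuples lie in one connected component $\Omega_I(X)$ of $\mathcal D_I(X)$. Note that $\Omega_I(X)\subset\Omega_I(Y)$ if $Y\subset X$.

\begin{lemma}\label{principal}
1. Totally positive tuples lie in $\Omega_I(\Sigma)$ for every $I$.\\[3pt]
2. Invertible $\mathrm{TP}_2$ tuples lie in $\Omega_{\{1\}}(\Sigma)$.\\[3pt]
3. If $d=2$, a real tuple with positive determinants and a gap on $X$ lies in $\Omega_{\{1\}}(X)$.
\end{lemma}
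\begin{proof}
1. All exterior powers of such a tuple are positive, so it has all gaps. Totally positive matrices form a connected set and have distinct positive eigenvalues \cite{FZ}. If $M$ is one of them, then $(M^n,\dots,M^n)$ is a Schottky tuple for large $n$.

2. The $\mathrm{TP}_2$ condition is convex in the logarithms of the entries. Strict invariance of a cone persists under small complex perturbations, also for singular matrices. So the $\mathrm{TP}_2$ tuples have a connected open neighbourhood in the space of complex tuples, in which every invertible tuple has gaps at $1$ and $2$. This neighbourhood stays connected when the hypersurfaces $\det A_a=0$ are removed, and it contains the totally positive tuples.

3. The tuples that map some closed round disc of $\mathbb P^1(\C)$ into its interior have a gap on $\Sigma$. They form a connected set which contains the tuples $(M^n,\dots,M^n)$ above. Each $A_a$ preserves the upper half-plane. If $R_z$ is the rotation of complex angle $z$, then $(R_{it}A_a)_a$ belongs to this set for all real $t$ of one sign. Let $t\to0$ and use that $\mathcal D_{\{1\}}(X)$ is open.
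\end{proof}

\begin{theorem}\label{general}
Let $X$ be an irreducible SFT, and let $\varphi$ and $I$ be as above. Consider the real tuples $A\in\Omega_I(X)$ for which there is $j\in I$ with
\begin{equation}\label{notie}
\alpha_j(\vec\lambda(\mu,A))<\alpha_i(\vec\lambda(\mu,A))\quad\text{for all $i\in I\setminus\{j\}$ and all $\varphi$-maximizing $\mu$.}
\end{equation}
For almost every such $A$, there is a finite set of periodic orbits which carries every $\varphi'$-maximizing measure of $A'$, for all real $(A',\varphi')$ close to $(A,\varphi)$ with $I(\varphi')\subset I$.
\end{theorem}

\subsection{Reduction to ground sets}
The Rauzy graph of order $n$ of a subshift $K$ has vertex set $\cL_n(K)$ and edge set $\cL_{n+1}(K)$. We call $K$ \emph{chain transitive} if all these graphs are strongly connected. This property is invariant under conjugacy. The SFTs defined by these graphs decrease to $K$, and their entropies decrease to $\ent(K)$.

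\begin{definition}
A \emph{ground set} of a real tuple $A$ is a non-empty chain transitive subshift $K\subset X$ for which there are $\beta\in\R$ and a H\"older function $h$ of the future such that
\begin{equation}\label{sub}
\beta-f_A+h\circ T-h\geq0\quad\text{on $X$, with equality on $K$.}
\end{equation}
\end{definition}

Every invariant measure on a ground set is $\varphi$-maximizing. Conversely, let $\beta=\max_\mu\int f_A\,d\mu$, and let $h(s)$ be the supremum of the Birkhoff sums of $f_A-\beta$ along words that can precede $s$. By the Ma\~n\'e lemma (see \cite{Bou}), $h$ is H\"older, with bounds that are locally uniform in $(A,\varphi)$. It satisfies the inequality in \eqref{sub}, with equality on the support of every maximizing measure.

A \emph{chart} consists of an SFT $X$, an index $j\in I$, and a polydisc $\cO$ with real centre and with closure in $\Omega_I(X)$. We require that $\cO$ be small enough for the choices of \S3.1, and that on $\cO$
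\begin{equation}\label{lead}
\frac{\sigma_{i+1}(A_v)}{\sigma_i(A_v)}\leq C\tau^{|v|}\,\frac{\sigma_{j+1}(A_v)}{\sigma_j(A_v)}\qquad(v\in\cL(X),\ i\in I\setminus\{j\}).
\end{equation}
We denote by $\cB$ the open real cube with the same centre as $\cO$ and half its radius.

\begin{proposition}\label{local}
In any chart, for almost every $A\in\cB$, every ground set of $A$ is a periodic orbit.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{general}, assuming Proposition \ref{local}]
Let $A$ satisfy \eqref{notie}, and let $K$ be a ground set of $A$. By compactness, the inequalities in \eqref{notie} hold for all invariant measures on some SFT $Y$ with $K\subset Y\subset X$. Up to $O(1)$, $\log(\sigma_i/\sigma_{i+1})(A_v)$ is a Birkhoff sum of a function that is continuous in the point and in $A$. So \eqref{lead} holds on $Y$ in a complex neighbourhood of $A$. There are countably many pairs $(Y,j)$, and for each of them countably many charts cover the real tuples concerned. Hence, outside a null set of $A$, every ground set is a periodic orbit.

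Fix such an $A$. Let $(A^l,\varphi^l)\to(A,\varphi)$, and let $K_l$ be the support of an ergodic $\varphi^l$-maximizing measure of $A^l$. Along a subsequence, the corresponding functions $h_l$ converge uniformly to a H\"older function, and $K_l$ converges to a subshift $K$. For each $n$ we have $\cL_n(K_l)=\cL_n(K)$ when $l$ is large. So $K$ is chain transitive, and it is a ground set of $A$. Thus $K$ is a periodic orbit, and $K_l=K$ for large $l$ in the subsequence.

If the theorem failed at $A$, we could choose $K_l$ different from each of the first $l$ periodic orbits, in some enumeration. This is a contradiction.
\end{proof}

Sections \ref{sec4} and \ref{sec5} prove Proposition \ref{local}. We fix a chart, and a single $\tau$ that works in all its estimates.

\section{Ground sets are interval exchanges}\label{sec4}
\subsection{Cross-ratios}
Let $x=pvs$ and $y=p'vs'$ be points of $X$ with $|v|\geq n_X$. For $i\in I$ put
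$$\chi_i(x,y)=\frac{\xi_i(pv)u_i(s')\cdot\xi_i(p'v)u_i(s)}{\xi_i(pv)u_i(s)\cdot\xi_i(p'v)u_i(s')}.$$
This does not change when $v$ is replaced by a longer common word. For $zs,zs'\in X$ and for $pz,p'z\in X$, define
$$\gamma_i^+(z;s,s')=\frac{\bar\xi_i(z)\big(u_i(s)\wedge u_i(s')\big)}{\xi_i(z)u_i(s)\cdot\xi_i(z)u_i(s')},\qquad
\gamma_i^-(p,p';z)=\frac{\big(\xi_i(p)\wedge\xi_i(p')\big)\bar u_i(z)}{\xi_i(p)u_i(z)\cdot\xi_i(p')u_i(z)}.$$
Write $[s,s']_i=\|u_i(s)\wedge u_i(s')\|$ and $[p,p']_i=\|\xi_i(p)\wedge\xi_i(p')\|$. When the index is omitted, it is $j$.

\begin{lemma}\label{factor}
Let $|v|$ be large, and fix a reference point $p^0vs^0\in X$. There is a holomorphic function $\theta_{i,v}$ on $\cO$, real on $\cB$, with $|\theta_{i,v}|\asymp\sigma_{i+1}(A_v)/\sigma_i(A_v)$, such that
\begin{equation}\label{fact}
-\log\chi_i(x,y)=\theta_{i,v}\Big(\gamma_i^-(p,p';vs^0)\,\gamma_i^+(p^0v;s,s')+O(\tau^{|v|})\,[p,p']_i[s,s']_i\Big).
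\end{equation}
Consequently, the function $\Psi=-\sum_{i\in I}\varphi_i\log\chi_i$ satisfies
\begin{equation}\label{psi}
\Psi(x,y)=\theta_v\big(\varphi_j\,\gamma^-\gamma^++O(\tau^{|v|})\big).
\end{equation}
\end{lemma}
\begin{proof}
With $B=\wedge^iA$, the Cauchy--Binet formula gives
$$1-\chi_i=\frac{\big(\xi_i(p)\wedge\xi_i(p')\big)\wedge^2\!B_v\,\big(u_i(s)\wedge u_i(s')\big)}{\xi_i(p)B_vu_i(s)\cdot\xi_i(p')B_vu_i(s')}.$$
Apply \eqref{dom} at the reference point to $B_v$ and to $\wedge^2B_v$, with scalars $t$ and $\bar t$, and put $\theta_{i,v}=\bar t/t^2$. The pairings that appear in the denominator are bounded below. This gives \eqref{fact} for $1-\chi_i$. Since $1-\chi_i=O(\tau^{|v|})$, it also holds for $-\log\chi_i$. Finally, \eqref{psi} follows from \eqref{lead}.
\end{proof}

\begin{lemma}\label{twist}
If $K$ is a ground set of $A$, and $x,y\in K$ share a long word $v$, then $\Psi(x,y)\geq0$ at $A$.
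\end{lemma}
\begin{proof}
Let $P$ be the word formed by the last $n$ letters of $pv$. Sum \eqref{sub} along $P$ for the futures $Ps'$ and $Ps$. Equality holds for the second one, so
$$\sum_{l<n}\big(f_A(T^lPs')-f_A(T^lPs)\big)\leq h(s')-h(s)+h(Ps)-h(Ps').$$
Let $n\to\infty$. By \eqref{dom},
$$\sum_{i\in I}\varphi_i\log\frac{|\xi_i(pv)u_i(s')|\,\|u_i(s)\|}{|\xi_i(pv)u_i(s)|\,\|u_i(s')\|}\leq h(s')-h(s).$$
Add the same inequality with $x$ and $y$ exchanged.
\end{proof}

\subsection{General position}
Let $\cF_R$ be the set of holomorphic functions $g$ on $\cO$ with $\sup_\cO|g|\leq R$ and $\sup_\cB|g|\geq1/R$.

\begin{lemma}\label{remez}
There are $a_R,C_R>0$ such that $\mathrm{Leb}\{A\in\cB \;|\; |g(A)|\leq t\}\leq C_Rt^{a_R}$ for all $g\in\cF_R$ and $t>0$.
\end{lemma}
\begin{proof}
By Montel's theorem, $\cF_R$ is compact. Given $g\in\cF_R$ and a point of $\overline\cB$, some derivative of $g$ in a real direction is non-zero at that point. Its real or imaginary part stays bounded away from zero at nearby points and for nearby functions. There, van der Corput's sublevel set estimate on lines and Fubini's theorem give the bound. Finitely many such neighbourhoods cover $\cF_R\times\overline\cB$.
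\end{proof}

Call two futures \emph{split} if their first letters differ, and two pasts \emph{split} if their last letters differ.

\begin{lemma}\label{nonzero}
There are $R$ and $n_0\geq n_X$ such that $\cF_R$ contains the functions $\gamma^+(z;s,s')$ and $\gamma^-(p,p';z)$ for all split pairs. It also contains $\Psi(pvs,p'vs')/\theta_v$ whenever both pairs are split and $|v|\geq n_0$.
\end{lemma}
\begin{proof}
For a matrix $g$, let $m(g)$ be the quotient of two of its minors in the columns $1,\dots,j$: the one in the rows $1,\dots,j-1,j+1$, divided by the one in the rows $1,\dots,j$. Suppose that $z$ ends with $c$, and that $s,s'$ begin with $a\neq b$. At a Schottky tuple, as $\epsilon\to0$, a non-zero multiple of $\gamma^+(z;s,s')$ tends to
$$m(g_c^{-1}g_b)-m(g_c^{-1}g_a).$$
This is non-zero for generic $(g_a)\in\mathcal G$. The zero set of $\gamma^+(z;s,s')$ does not depend on normalizations, so it is a proper analytic subset of the connected set $\Omega_I(X)$. Hence $\gamma^+(z;s,s')$ does not vanish identically on $\cO$, nor on $\cB$. The same holds for $\gamma^-$, and for the products $\gamma^-\gamma^+$.

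These functions are uniformly bounded, and they depend continuously on half-sequences that range over compact sets. So they lie in one $\cF_R$. The last assertion follows from \eqref{psi}, after increasing $R$.
\end{proof}

\begin{proposition}\label{entropy}
For almost every $A\in\cB$, every ground set has zero entropy.
\end{proposition}
\begin{proof}
Let $a=a_R$, with $R$ as in Lemma \ref{nonzero}. The matrices are uniformly invertible, so $|\theta_v|\geq e^{-M|v|}$ for some $M>0$. Choose $\delta\in(0,1)$ with $e^{2M\delta}\leq\tau^{-1/2}$. Given $h_0>0$, choose $\eta>0$ with
$$17\eta\leq\delta h_0\qquad\text{and}\qquad e^{16\eta}\tau^{a/2}<1.$$
Fix an SFT $Y\subset X$, of entropy $h$. By countability, it suffices to show that the set of $A$ having a ground set $K\subset Y$ with $\ent(K)\geq\max(h_0,h-\eta)$ is null.

Let $N$ be large in terms of $Y$, so that $|\cL_n(Y)|\leq e^{(h+\eta)n}$ for $n\geq(1-\delta)N-1$. A \emph{rectangle} consists of a word $v_0$ of length $n_0$ and words $P,P',F,F'$ of length $N$ such that the four words
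$$Pv_0F,\quad P'v_0F',\quad Pv_0F',\quad P'v_0F$$
lie in $\cL(Y)$. There are at most $k^{n_0}e^{(4h+4\eta)N}$ rectangles. Call a rectangle \emph{thin} if $P,P'$ share their last $\lceil\delta N\rceil$ letters, or if $F,F'$ share their first $\lceil\delta N\rceil$ letters. The number of thin rectangles is at most
$$2k^{n_0}e^{(h+\eta)(4-\delta)N}\leq2k^{n_0}e^{(4h-13\eta)N}.$$

For each rectangle that is not thin, fix once and for all pasts $p,p'$ that end with $P,P'$ and futures $s,s'$ that begin with $F,F'$, all compatible with $v_0$. Let $v$ be the maximal common word of $pv_0s$ and $p'v_0s'$ around $v_0$. Then $|v|\leq n_0+2\delta N$, and $g=\Psi(pv_0s,p'v_0s')/\theta_v$ belongs to $\cF_R$.

Now let $A$ and $K$ be as above. For some $v_0$, at least $k^{-n_0}e^{2(h-\eta)N}$ pairs $(P,F)$ satisfy $Pv_0F\in\cL(K)$. By two applications of the Cauchy--Schwarz inequality, the number of rectangles whose four words lie in $\cL(K)$ is at least
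$$\frac{\big(k^{-n_0}e^{2(h-\eta)N}\big)^4}{|\cL_N(Y)|^4}\geq k^{-4n_0}e^{(4h-12\eta)N}.$$
At least half of these are not thin. For such a rectangle, apply Lemma \ref{twist} to points of $K$ containing the first two words, and then to points containing the last two. Exchanging the futures changes the sign of $\Psi$, and $\Psi$ is H\"older. Hence $|\Psi(pv_0s,p'v_0s')|\leq C\tau^N$ at $A$, and so $|g(A)|\leq C\tau^{N/2}$.

For each fixed rectangle, this inequality holds on a set of measure $O(\tau^{aN/2})$, by Lemma \ref{remez}. At our $A$, it holds for a proportion at least $C^{-1}e^{-16\eta N}$ of all rectangles. By Markov's inequality, these $A$ lie in a set of measure $O(e^{16\eta N}\tau^{aN/2})$. Let $N\to\infty$.
\end{proof}

\begin{lemma}\label{separation}
For almost every $A\in\cB$, every ground set $K$ lies in an SFT $Y\subset X$ on which, for some $c>0$,
\begin{equation}\label{sep}
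|\gamma^+(z;s,s')|\geq c\,[s,s']>0\qquad(zs,zs'\in Y,\ s\neq s'),
\end{equation}
and likewise for $\gamma^-$.
\end{lemma}
\begin{proof}
Let $Y$ be an SFT with $e^{3\ent(Y)}\tau^{a}<1$. Consider the triples $(z,s,s')$ in $Y$ with $s,s'$ split. Up to an error $O(\tau^N)$, they give at most $|\cL_N(Y)|^3$ different functions $\gamma^+$. By Lemmas \ref{remez} and \ref{nonzero}, the tuples at which one of these triples has $\gamma^+=0$ lie in a set of measure $O(|\cL_N(Y)|^3\tau^{aN})$. This tends to $0$, so they form a null set. By Proposition \ref{entropy}, for almost every $A$ each ground set lies in such a $Y$. By compactness, $|\gamma^+|$ is bounded below on its split triples.

If $s,s'$ are split and $b$ is a word, equivariance gives
\begin{equation}\label{equiv}
\gamma^+(z;bs,bs')=\theta\,\gamma^+(zb;s,s'),
\end{equation}
where $\theta$ depends only on $z$ and $b$, and $|\theta|\asymp\|\wedge^2B_b\|/\|B_b\|^2$ with $B=\wedge^jA$. Also $[bs,bs']\leq C\|\wedge^2B_b\|/\|B_b\|^2$. This proves \eqref{sep}. The identity \eqref{equiv} holds for pairs that are not split as well. The proof for $\gamma^-$ is symmetric.
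\end{proof}

\subsection{The order}
An \emph{interval} of a compact set $K\subset\R$ is its intersection with a real interval.

\begin{proposition}\label{iet}
For almost every $A\in\cB$, every ground set $K$ embeds in $\R$ with the following property. There is a partition of $K$ into clopen intervals $I_1,\dots,I_r$ such that $x_0$ is constant on each $I_l$, and $T$ maps each $I_l$ monotonically onto an interval.
\end{proposition}
\begin{proof}
Take $Y$ as in Lemma \ref{separation}, choose all reference points in $Y$, and let $n$ be large. Let $x=pvs$ and $y=p'vs'$ be points of $K$ with $|v|=n$, $p\neq p'$ and $s\neq s'$. At their maximal common word, $|\gamma^-\gamma^+|$ is bounded below. So \eqref{fact} and \eqref{psi} show that $\Psi$ and $-\varphi_j\log\chi_j$ have the same sign, and Lemma \ref{twist} gives $-\varphi_j\log\chi_j\geq0$. Now apply \eqref{fact} at $v$. By \eqref{sep} the main term dominates the error, so
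\begin{equation}\label{chain}
\varphi_j\,\theta_v\,\gamma^-(p,p';vs^0)\,\gamma^+(p^0v;s,s')\geq0.
\end{equation}
This also holds, trivially, if $p=p'$ or $s=s'$.

Since $\bar\xi=\xi\wedge\xi'$, we have $\gamma^+(p^0v;s,s')=\pi^+(s')-\pi^+(s)$, where
$$\pi^+(s)=\frac{\xi'(p^0v)u(s)}{\xi(p^0v)u(s)}.$$
Likewise $\varphi_j\theta_v\gamma^-=\pi^-(p')-\pi^-(p)$ for some function $\pi^-$. Both functions are continuous, and they are injective by \eqref{sep}. By \eqref{chain}, the cylinder $K_v=\{x\in K \;|\; x_0\dots x_{n-1}=v\}$ is totally ordered by the product order of $(\pi^-,\pi^+)$. So $\pi^-+\pi^+$ embeds $K_v$ in $\R$. We translate these embeddings into disjoint real intervals.

We claim that $T$ is monotone from $K_{va}$ to $K_{v'}$, where $va=a'v'$. If two pasts $z,z'$ share their last $n$ letters, then
$$\gamma^+(z;s,s')-\gamma^+(z';s,s')=O(\tau^n)[s,s'],$$
so they give the same sign by \eqref{sep}. Together with \eqref{equiv}, this shows that on $K_{va}$ the shift either preserves or reverses the order of futures. The same is true for pasts. If the two behaviours agree, the claim follows. If they disagree, then \eqref{chain} for $v$ and for $v'$ forces any two points of $K_{va}$ to have the same past or the same future. Then all of them have the same past, or all have the same future, and the claim again follows.

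A clopen subset of a compact subset of $\R$ is a finite union of intervals. Cut each $K_{va}$ into intervals, cut their images into intervals, and pull these back.
\end{proof}

\section{Ground sets are periodic}\label{sec5}
\subsection{Currents}
Let $K$ be as in Proposition \ref{iet}. Coding by $I_1,\dots,I_r$ is a conjugacy. Let $\cR_n$ be the Rauzy graph of order $n$ of this coding; it is strongly connected. Cylinders $[e]$ now refer to this coding, and by induction on the length they are intervals.

An \emph{$n$-cycle} is a closed walk in $\cR_n$. It spells a periodic word $w$ in the letters $1,\dots,k$, all of whose subwords of length $n+1$ lie in $\cL(K)$. A \emph{flow} on $\cR_n$ is a function on the edges that satisfies Kirchhoff's law. A \emph{current} is a $T$-invariant, finitely additive, $\Z$-valued measure $\nu$ on the clopen subsets of $K$. A current defines an integer flow on each $\cR_n$, and an $n$-cycle defines one on $\cR_n$.

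\begin{lemma}\label{currents}
1. For $n\geq1$, the graph $\cR_n$ has at most $rn$ vertices, and its space of flows has dimension at most $r$.\\[3pt]
2. For all $n$ larger than some $n_1$, every integer flow on $\cR_n$ comes from a unique current.\\[3pt]
3. The flow of a current $\nu$ on $\cR_n$ can be written as $\sum_wm_w\,w$, where $w$ runs over at most $2^r$ cycles with $|w|\leq rn$, and the $m_w$ are integers with $|m_w|\leq C_\nu n$.
\end{lemma}
\begin{proof}
Let $e$ be a vertex of $\cR_n$. The non-empty sets $T[le]=TI_l\cap[e]$ partition $[e]$ into intervals, and so do the non-empty sets $[el']$. The bipartite graph that records their intersections is a forest. Indeed, of the two leftmost intervals one is contained in the other, so it is a leaf, and we can remove it and continue.

A flow on $\cR_{n+1}$ projects to a flow on $\cR_n$. Its values on the words $lel'$ form a function on the edges of this forest, and the sum at each vertex of the forest is a value of the projected flow. By removing leaves, we see that these sums determine the function, through integer combinations.

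So the projection of flows is injective. The dimension of the space of flows is therefore non-increasing in $n$, and it equals $r$ for $n=0$. This dimension is the number of edges minus the number of vertices plus one, which gives 1. For large $n$ the projection is bijective, and its inverse preserves integrality. This gives 2.

For 3, let $M_n$ be the maximum of $|\nu(U)|$ over the initial segments $U$ of $K$ that are unions of cylinders of length $n$. Such a segment for $n+1$ is a union of whole pieces and of an initial segment of one piece $I_l$. The image of the latter under $T$ is $TI_l\cap U'$ or $TI_l\setminus U'$, where $U'$ is a segment for $n$. The set $TI_l\cap U'$ is empty, or is $TI_l$, or is $U'$ with a fixed initial segment removed. Hence $M_{n+1}\leq M_n+O(1)$, and $\nu$ is $O(n)$ on the edges of $\cR_n$.

The simple cycles of $\cR_n$ are distinct vectors with entries $0$ and $1$ in a space of dimension at most $r$. So there are at most $2^r$ of them, and they cover all edges. Adding $O(n)$ times their sum makes the flow non-negative. A non-negative integer flow is a sum of simple cycles, with multiplicities bounded by its maximum.
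\end{proof}

Let $g$ be a H\"older function of the future on $X$. With the coefficients of Lemma \ref{currents} for $\cR_n$, put
\begin{equation}\label{int}
\int g\,d\nu=\lim_{n\to\infty}\sum_wm_w\,\Sigma_wg.
\end{equation}
To see that the limit exists, define $g_n$ on each cylinder of $\cL_{n+1}(K)$ as the value of $g$ at some point of $K$ in it. Then $\sum m_w\Sigma_wg_n$ is the integral of $g_n$ against $\nu$, and $\sum|m_w||w|=O(n^2)$. Since $g_n-g$ and $g_{n+1}-g_n$ are exponentially small, the limit exists and the convergence is exponential, uniformly for uniformly H\"older $g$. The integral is zero if $g$ is a coboundary or if $g$ vanishes on $K$. If $g$ depends on at most $n+1$ consecutive letters, the $n$-th term of \eqref{int} is already equal to the integral.

\begin{proposition}\label{vanish}
For almost every $A\in\cB$, every ground set $K$ of $A$ has the following property. If $\nu$ is a current on $K$ with $\nu(K)=0$, then $\int f_{A'}\,d\nu=0$ for all $A'\in\Omega_I(X)$.
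\end{proposition}
\begin{proof}
The holomorphic functions $\Phi_n(A')=\sum_wm_w\Sigma_w\tilde f_{A'}$ converge uniformly on $\cO$ to a function $\Phi$. By \eqref{sub} and $\nu(K)=0$, we have $\Phi(A)=0$, so $\Phi_n(A)$ is exponentially small.

Suppose that $\Phi\not\equiv0$. Then there is an integer $R$ such that, for all large $n$:
\begin{itemize}
\item $\Phi_n\in\cF_R$ and $|\Phi_n(A)|\leq e^{-n/R}$;
\item $\Phi_n$ has at most $R$ terms, each with $|w|\leq Rn$ and $|m_w|\leq Rn$.
\end{itemize}
Since $\ent(K)=0$, we can choose an SFT $Y$ with $K\subset Y\subset X$ and $R^3\ent(Y)<a_R$. For large $n$, the words $w$ belong to $\cL(Y)$.

For given $R$ and $Y$, there are at most $\exp(R^2\ent(Y)n+o(n))$ functions of this form. By Lemma \ref{remez}, the tuples at which one of them is at most $e^{-n/R}$ in modulus form a set of measure at most
$$\exp\big(R^2\ent(Y)n-a_Rn/R+o(n)\big).$$
This tends to $0$. So $A$ lies in a null set that depends only on $(R,Y)$, and there are countably many such pairs.

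Outside their union, $\Phi\equiv0$ on $\cO$. On $\Omega_I(X)$, the function $\int f_{A'}\,d\nu$ is a locally uniform limit of the pluriharmonic functions $\sum m_w\varphi(\lambda(A'_w))$. It is therefore real analytic. It equals $\mathrm{Re}\,\Phi=0$ on $\cO$, so it vanishes everywhere.
\end{proof}

\subsection{Schr\"odinger operators}
For $V\in\R^k$ and $x\in\Sigma$, let $H_x$ be the operator on $\ell^2(\Z)$ given by
$$(H_x\psi)(l)=\psi(l+1)+\psi(l-1)+V_{x_l}\psi(l).$$
Put
$$g_m(x)=\langle\delta_0,H_x^m\delta_0\rangle,\qquad M_a(E)=\begin{pmatrix}E-V_a&-1\\1&0\end{pmatrix}.$$
The function $g_m$ depends on at most $m+1$ consecutive letters. The density of states of an ergodic measure $\mu$ is the probability measure $\cN$ with moments $\int g_m\,d\mu$. We use the following facts; see \cite{DF} for the first two.
\begin{itemize}
\item[(i)] The Lyapunov exponent of $M(E)$ is $L(E)=\int\log|E-t|\,d\cN(t)$, and $\cN$ has no atoms.
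\item[(ii)] For a periodic word $w$, the density of states $\cN_w$ is carried by the set where $\rho(M_w(E))=1$. If $E$ is outside this set, then $|w|\,\cN_w((-\infty,E])$ is an integer.
\item[(iii)] (Kotani \cite{Ko}) If an ergodic potential takes finitely many values and is not periodic, then $L(E)>0$ for Lebesgue almost every $E$.
\item[(iv)] (Avalanche principle \cite{GS,DK}) There is $\Lambda_0$ with the following property. Let $\Lambda\geq\Lambda_0$, and let $Z_1,\dots,Z_l\in\mathrm{SL}(2,\R)$ satisfy $\|Z_i\|\geq\Lambda$ and $\|Z_iZ_{i+1}\|\geq\Lambda^{-1/2}\|Z_i\|\|Z_{i+1}\|$. Then $\|Z_1\cdots Z_l\|\geq\Lambda^{l/4}$.
\end{itemize}

The next statement completes the proof of Proposition \ref{local}.

\begin{proposition}\label{rigid}
A ground set $K$ that satisfies the conclusions of Propositions \ref{iet} and \ref{vanish} is a periodic orbit.
\end{proposition}
\begin{proof}
\emph{Step 1: moments.} Let $\nu$ be a current with $\nu(K)=0$. For large real $E$, consider the block diagonal matrices
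$$A'_a=\mathrm{diag}\big(E^{2(j-1)},\dots,E^4,E^2,\;M_a(E),\;E^{-2},E^{-4},\dots\big),$$
where the block $M_a(E)$ occupies the rows $j$ and $j+1$. As $E\to\infty$, their eigenvectors tend to the coordinate axes, and the ratios of consecutive eigenvalues tend to $0$. So $A'$ is a Schottky tuple, and it lies in $\Omega_I(X)$.

We have $\varphi(\lambda(A'_w))=\varphi_j\log\rho(M_w(E))+c_E|w|$ for a constant $c_E$. By (i),
$$\log\rho(M_w(E))=|w|\log E-\sum_{m\geq1}\frac{\Sigma_wg_m}{mE^m}.$$
Insert this in \eqref{int}. The terms with $m\leq n$ are exact, and the others contribute $O(n^2(C/E)^n)$. So Proposition \ref{vanish} gives $\sum_m(mE^m)^{-1}\int g_m\,d\nu=0$ for all large $E$. Hence $\int g_m\,d\nu=0$ for all $m$ and all $V$.

The part of $g_{2n+2}$ that is quadratic in $V$ is a sum over closed walks on $\Z$ with $2n$ steps and two pauses. The pauses are at distance at most $n$, and the distance $n$ occurs. By induction on $n$, it follows that $\int V_{x_0}V_{x_n}\,d\nu=0$. Taking for $V$ the indicator of each letter and summing, we get $\int\mathbf 1_{\{x_0=x_n\}}\,d\nu=0$.

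Fix a current $\nu_0$ with $q=\nu_0(K)>0$, for instance one that comes from a cycle. For any current $\nu$, we can apply the above to $q\nu-\nu(K)\nu_0$. This gives
\begin{equation}\label{prop}
\int g\,d\nu=\frac{\nu(K)}q\int g\,d\nu_0\qquad\text{for $g=g_m$ and $g=\mathbf 1_{\{x_0=x_m\}}$.}
\end{equation}
By Lemma \ref{currents}, when $n\geq\max(m,n_1)$ this identity also holds for $n$-cycles. It holds for invariant probability measures on $K$ too, since they define real flows.

\emph{Step 2: short cycles.} Suppose that, for some $n\geq n_1$, there is an $n$-cycle of length $l\leq n$. The function $\mathbf 1_{\{x_0=x_l\}}$ has average $1$ on it, and so on every $n$-cycle by \eqref{prop}. Every edge lies on a cycle, so $x_0=x_l$ on $K$. Then $K$ is finite and chain transitive, that is, a periodic orbit.

We may therefore assume that, for $n\geq n_1$, all $n$-cycles are longer than $n$. In particular, $K$ has no periodic point. We shall reach a contradiction.

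\emph{Step 3: almost every energy lies in a gap.} Take $V_a=a$. By \eqref{prop}, all ergodic measures on $K$ have the same density of states $\cN$. By (iii), $L(E)>0$ almost everywhere.

The graph $\cR_n$ is strongly connected and is not a single cycle. So every cycle meets a vertex with at least two outgoing edges. By Lemma \ref{currents}, there are fewer than $r$ such vertices, and they have at most $2r$ outgoing edges in total. Cutting paths at these vertices gives at most $2r$ different segments, each of length at most $rn$. A \emph{block} is a path made of $r$ consecutive segments. There are at most $(2r)^r$ blocks. Each of them contains a cycle, so its length lies in $(n,r^2n]$.

Let $w$ be a block of $\cR_n$, or a path made of two blocks, and let $n\to\infty$. The empirical measures of $w$ accumulate only on invariant measures on $K$. So the eigenvalue distribution of the Dirichlet restriction of $H$ to $w$ converges to $\cN$, because its moments do. Up to sign, the four entries of $M_w(E)$ are the characteristic polynomials of the Dirichlet restrictions to $w$ and to $w$ with one or both end letters removed. The map $t\mapsto\log|\cdot-t|$ is continuous with values in $L^1_{\mathrm{loc}}(\R)$. Therefore
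$$\frac1{|w|}\log\|M_w(\cdot)\|\longrightarrow L\qquad\text{in }L^1_{\mathrm{loc}}(\R).$$
The number of words $w$ is bounded. So, along a subsequence of $n$, the convergence holds at almost every $E$ for all of them at once.

Fix such an $E$ with $L(E)>0$. For a large $n$ in the subsequence, consecutive blocks satisfy the hypotheses of (iv) with $\Lambda=e^{nL(E)/2}$, and with strict inequalities. These persist on an open interval $U$ containing $E$. If $w$ is an $n'$-cycle with $n'\geq n$, then $w^\infty$ is a concatenation of blocks of $\cR_n$. So $\rho(M_w)>1$ on $U$, and $\cN_w(U)=0$. By \eqref{prop}, $\cN_w$ and $\cN$ have the same moments up to order $n'$. Letting $n'\to\infty$, we get $\cN(U)=0$.

\emph{Step 4: the values in the gaps.} All the spectra lie in $[-1,k+2]$. By the Bernstein--Walsh theorem, there are polynomials $P_{n'}$ of degree at most $n'$ that converge exponentially fast to $\mathbf 1_{(-\infty,E]}$, uniformly on $[-1,k+2]\setminus U$. Write the flow of $\nu_0$ on $\cR_{n'}$ as $\sum m_ww$. By \eqref{prop},
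$$q\int P_{n'}\,d\cN=\sum_wm_w\,|w|\int P_{n'}\,d\cN_w.$$
By (ii), and since $\sum|m_w||w|=O(n'^2)$, the right-hand side is exponentially close to an integer. Letting $n'\to\infty$, we find that $q\,\cN((-\infty,E])$ is an integer.

This holds for almost every $E$. But $E\mapsto\cN((-\infty,E])$ is continuous by (i), and it increases from $0$ to $1$. This is a contradiction.
\end{proof}

\section{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thmA}]
Singular tuples form a null set. Apply Theorem \ref{general} and Lemma \ref{principal} with $X=\Sigma$ and $\varphi=\pm\omega_1$. Here $I=\{1\}$, so \eqref{notie} is void. The Birkhoff sums of $f_A$ are $\pm\log\|A_w\|+O(1)$, so the maximum of $\int f_A\,d\mu$ is $\pm\log\varrho^\pm(A)$. Thus almost every tuple is stably finite for both radii. This is an open condition by definition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
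We may assume that $A$ has no invariant line. Write $\varrho=\varrho^+(A)$. There is an extremal norm, that is, a norm in which every $A_a$ has operator norm at most $\varrho$. For tuples $A'$ near $A$, the operator norms of extremal norms agree with the Euclidean one up to a fixed factor $M$, and $\varrho^+$ is continuous \cite{Wi}. Also, $\log\varrho^+(A')$ is the top exponent of some ergodic measure, and every word $w$ in its support has extremal norm $\varrho^+(A')^{|w|}$ \cite{Mo}.

Suppose first that $\varrho^2>\max_a\det A_a$. For large $n$, let $X$ be the SFT defined by requiring $\|A_w\|\geq\varrho^{|w|}/(2M)$ for all subwords of length $n$ or $2n$. It carries the above measures for all $A'$ near $A$. We have $\|A_w\|\leq M\varrho^{|w|}$ for all $w$. So (iv) applies to the products of length $n$, normalized to have determinant $1$, and shows that $A$ has a gap on $X$. By Lemma \ref{principal}, Theorem \ref{general} applies to each irreducible component of $X$. There are countably many SFTs, so almost every such $A$ is stably finite.

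Otherwise, say $\varrho^2=\det A_1$. Both eigenvalues of $A_1$ then have modulus $\varrho$. Outside a null set, $A_1/\varrho$ is conjugate to an irrational rotation. The extremal norm must then be the Euclidean norm that this rotation preserves. In this norm $\|A_a\|\leq\sqrt{\det A_1}$ for all $a$. Outside a further null set, the inequality is strict for all $a\neq1$. The invariant Euclidean norm depends continuously on $A_1$, so $\varrho^+(A')=\rho(A_1')$ for $A'$ near $A$.
\end{proof}

For Theorem \ref{thmC} we must show that ties among the $\alpha_i$ are negligible.

\begin{lemma}\label{crit}
Let $\mathcal V$ be as in Theorem \ref{thmC}, let $\mu$ be an invariant measure on $\Sigma$, and let $i\neq j$. Then the function $A\mapsto(\alpha_i-\alpha_j)(\vec\lambda(\mu,A))$ has no critical point in $\mathcal V$.
\end{lemma}
\begin{proof}
Along the deformation $\exp(tZ_a)A_a$, the derivative of $\omega_l(\vec\lambda(\mu,A))$ at $t=0$ is (see \cite{Ru})
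$$\int\frac{\xi_l(p)\,Z_{s_0}\,u_l(s)}{\xi_l(p)\,u_l(s)}\,d\mu(ps),$$
where $Z_a$ acts on $\wedge^l\R^d$ as a derivation.

In case (a), take $Z_a=g_aZg_a^{-1}$ with $Z$ diagonal. As $\epsilon\to0$, the line of $u_l(s)$ tends to an eigenline of $Z_{s_0}$ with eigenvalue $\omega_l(Z)$. So the integrand tends to $\omega_l(Z)$ uniformly. It suffices to choose $Z$ with $\alpha_i(Z)\neq\alpha_j(Z)$.

In case (b), $u_l$ and $\xi_l$ have positive coordinates. Take for all $Z_a$ the matrix unit $e_{1d}$. Then the derivative of $\omega_l$ has sign $(-1)^{l-1}$ for $l<d$, and it is zero for $l=d$. So the derivative of $\alpha_l=2\omega_l-\omega_{l-1}-\omega_{l+1}$ has sign $(-1)^{l-1}$. This settles the case where $i-j$ is odd. There remains $\alpha_1-\alpha_3=2\omega_1-2\omega_3+\omega_4$ for $d=4$. With $Z_a=e_{13}$, the derivatives of $\omega_1$, $\omega_3$ and $\omega_4$ are positive, negative and zero respectively.
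\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Put $\beta_\mu(A,\varphi)=\varphi(\vec\lambda(\mu,A))$ and $\beta=\max_\mu\beta_\mu$. Then $\beta(A,\cdot)$ is the support function of $J(S)$. The functions $\beta_\mu$ are locally uniformly bounded in $C^2$, so $\beta$ is locally semiconvex. By Alexandrov's theorem, at almost every point $\beta$ has a second order expansion and $\nabla\beta$ is differentiable \cite[Theorem 14.25]{Vi}. At such a point, every maximizing $\mu$ satisfies $\vec\lambda(\mu,A)=\nabla_\varphi\beta$.

Let $G=\alpha_i-\alpha_j$ with $i\neq j$, viewed as a direction in the space of linear forms. Suppose that the set $\{\partial_G\beta=0\}$ has positive measure. Choose a density point of it at which Alexandrov's theorem applies, and a maximizing measure $\mu$ there. At this point all first derivatives of $\partial_G\beta$ vanish.

The function $\beta-\beta_\mu$ has a minimum at this point, so its Hessian is positive semidefinite. The $(G,G)$ entry of this Hessian is zero, since $\beta_\mu$ is linear in $\varphi$. So its whole $G$-row is zero, and
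$$\partial_A\partial_G\beta_\mu=\partial_A\partial_G\beta=0.$$
This contradicts Lemma \ref{crit}, because $\partial_G\beta_\mu=G(\vec\lambda(\mu,A))$. Hence \eqref{notie} holds for almost every $(A,\varphi)$.

Let $\mathcal U$ be the set of pairs $(A,\varphi)$, with all $\varphi_i\neq0$, at which the conclusion of Theorem \ref{general} holds for $X=\Sigma$. It is open. By that theorem, Lemma \ref{principal} and Fubini's theorem, it has full measure. So, for almost every $A$, the forms $\varphi$ with $(A,\varphi)\in\mathcal U$ make up an open set of full measure. Near each of them, the support function of $J(S)$ is the maximum of finitely many linear functions $\varphi'\mapsto\varphi'(\lambda(A_w))/|w|$. Outside finitely many hyperplanes, it therefore coincides locally with one of these functions. The corresponding point $\lambda(A_w)/|w|$ is a periodic vertex.
\end{proof}

\end{document}
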